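\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcounter{claim}[lemma]
\newenvironment{claim}{\par\medskip\refstepcounter{claim}\noindent\emph{Claim \theclaim.} }{\par\medskip}
\newenvironment{pf}{\par\noindent\emph{Proof:} }{\hfill{\scriptsize$\blacksquare$}\par\medskip}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Rnn}{\mathbb R_{+}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\load}{load}

\title{A Converse to the Geometric Separator Theorem:\\
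Which Graphs Have Separators for Arbitrary Costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A class of graphs has a \emph{$p$-separator theorem for arbitrary costs} if, for all vertex costs $\tau$ and all vertex weights, each of its graphs has a balanced separator of cost $O(\norm\tau_p)$. Steurer showed that such a theorem yields perfectly balanced $k$-way partitions with small maximum boundary cost, and asked which classes have one.

We give a complete answer. A class has such a theorem for some $p>1$ if and only if its graphs are intersection graphs of low-density families of sets in a Euclidean space of fixed dimension. For bounded degree, this holds if and only if the vertices can be drawn as disjoint balls such that adjacent balls are close relative to their radii. So the geometric separator theorem of Miller, Teng, Thurston and Vavasis has a converse once costs are allowed. Dimension $\lfloor p/(p-1)\rfloor+1$ suffices, which is at most one above the optimum, and the critical value of $p/(p-1)$ equals the critical exponent of a geometric packing condition.

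It follows that the graphs excluding any fixed minor are low-density graphs in $\R^3$. We also obtain an intrinsic characterization of the bounded-degree graphs that map regularly into a real hyperbolic space. All of this fails for unit costs, even when the separators have logarithmic size.
\end{abstract}

\section{Introduction}

We study graphs that can be split evenly at low cost, no matter how costs and weights are assigned to their vertices. Here ``low'' means at most proportional to the $p$-norm of the costs, for some fixed $p>1$. With unit costs this is the familiar bound $O(n^{1/p})$ on the size of a separator.

The property comes from load balancing. Vertices are jobs, weights are running times, and costs measure communication. Steurer~\cite{steurer} proved that a bounded-degree graph with this property can be divided among $k$ machines so that the loads are as even as greedy packing can guarantee, while the boundary of every part has cost $O(\norm c_p/k^{1/p}+\norm c_\infty)$. Here $c$ denotes the edge costs. His work leaves open which graphs have the property. It was known for planar graphs, and he proved it for grids up to a logarithmic factor. He conjectured that it holds for many classes that have a separator theorem for unit costs.

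One source of examples is geometry. If the vertices are disjoint balls in $\R^d$ and edges only join nearby balls, as in a well-shaped mesh, then a random sphere is a cheap separator. Our aim is to show that there is no other source. \emph{Every} class with a separator theorem for arbitrary costs has a geometric representation in bounded dimension, and this representation in turn proves the separator theorem, with an arbitrarily small loss in the exponent.

For planar graphs, such a representation is provided by Koebe's circle packing theorem. Our result can be read as a coarse circle packing theorem for all dimensions, whose only hypothesis is the existence of separators.

\subsubsection*{Previous Work and Contributions}

Separators of size $O(\sqrt n)$ exist in planar graphs~\cite{lt} and in graphs that exclude a minor~\cite{ast}. The optimal dependence on the excluded minor was determined recently~\cite{lin,cls}. Versions with costs for planar graphs are due to Gazit and Miller~\cite{gm} and Djidjev~\cite{djidjev}. Dvo\v r\'ak~\cite{dvorak} studies a weaker requirement, in which a few vertices may be removed for free and the others are compared with the total cost.

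Miller, Teng, Thurston and Vavasis~\cite{mttv1,mttv2} proved that sphere packings and overlap graphs in $\R^d$, which include the well-shaped meshes, have separators of size $O(n^{1-1/d})$. Smith and Wormald~\cite{sw} gave an elementary approach to such theorems. Har-Peled and Quanrud~\cite{hq} treat the more general \emph{low-density graphs}. All these results lead from geometry to separators. Our contribution is the opposite implication.

\paragraph*{From combinatorics to geometry.}
Necessary conditions for a graph to be packable in $\R^d$, or to map regularly into hyperbolic space, were found by Benjamini and Schramm~\cite{bs}, by Benjamini, Schramm and Tim\'ar~\cite{bst}, and by Hume, Mackay and Tessera~\cite{hmt}. We know of no earlier condition that is both necessary and sufficient. The closest results in the constructive direction assume a metric to begin with. Krauthgamer and Lee~\cite{kl} embed graphs of polynomial growth into lattices. Keith and Laakso~\cite{keith} and Carrasco Piaggio~\cite{carrasco} use moduli of curve families to lower the dimension of a space that is already doubling. In our setting no metric is given, and even binary trees, which grow exponentially, must be covered.

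\paragraph*{Excluded minors.}
Graphs with an excluded minor are known to be touching graphs of comparable boxes, in a dimension that depends on the minor~\cite{boxes}. We obtain low-density representations in dimension three for every excluded minor, and for bounded degree we obtain disjoint balls in $\R^3$. No structure theory is used.

\paragraph*{Techniques.}
We pass from costs to vertex lengths by duality, in the spirit of Biswal, Lee and Rao~\cite{blr}. The lengths are rounded with the exponential shifts of Miller, Peng and Xu~\cite{mpx}. We avoid the usual logarithmic loss by ranking the vertices, an idea related to prioritized embeddings~\cite{efn}. The representation is then built one scale at a time, with the local lemma, as in~\cite{kl,nn}. Each step combines the radial projection of Federer and Fleming~\cite{ff} with random displacements, which are also used in thick embeddings~\cite{gg}. The new point is an invariant that survives any number of scales: separators break up the mass near every grid cube faster than zooming in makes it grow.

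\subsubsection*{Notation}

Graphs are simple and, except in Corollary~\ref{cor:hyp}, finite. For $f\colon V\to\Rnn$ and $S\subseteq V$ we write $f(S)=\sum_{v\in S}f(v)$. Throughout, $1<p<\infty$ and $q=p/(p-1)$.

Distances and diameters in $\R^d$ refer to the maximum norm $\norm\cdot$, and the Euclidean norm is written $|\cdot|$. Cubes are closed and axis-parallel, and balls are Euclidean. The \emph{$\delta$-grid} consists of the cubes $\delta(z+[0,1]^d)$ with $z\in\Z^d$. Its \emph{skeleton} is the union of their boundaries.

\section{Separators for Arbitrary Costs}

In this section we define the combinatorial and the geometric side of the equivalence and state our results.

\begin{definition}[Separability]
Let $G=(V,E)$ be a graph with weights $w\colon V\to\Rnn$. A set $S\subseteq V$ is a \emph{$w$-balanced separator} if every component of $G-S$ has weight at most $\frac23w(V)$.

The \emph{$p$-separability} $\beta_p(G)$ is the least number $\sigma$ such that, for all weights $w$ and all costs $\tau\colon V\to\Rnn$, some $w$-balanced separator $S$ satisfies $\tau(S)\le\sigma\norm\tau_p$. A class has a \emph{$p$-separator theorem for arbitrary costs} if $\beta_p$ is bounded on it.
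\end{definition}

Since costs and weights may vanish, $\beta_p$ does not increase when we pass to a subgraph.

\begin{definition}[Thin Families]
Let $(X_v)_{v\in V}$ be a finite family of bounded subsets of $\R^d$, each of positive diameter. The family is \emph{$(s,\rho)$-thin} if every cube $B$, of side $R>0$ say, satisfies
\[
\sum_{v\,:\,X_v\cap B\ne\emptyset}\min\{1,\diam X_v/R\}^s\le\rho .
\]
It has \emph{density} at most $\rho$ if every cube meets at most $\rho$ sets whose diameter is at least the side of the cube.
\end{definition}

Up to factors depending on $d$, this is the density used in~\cite{hq}. The sets need not be connected. An $(s,\rho)$-thin family has density at most $\rho$. Conversely, if the density is at most $\rho$, then a cube of side $R$ meets at most $2^{jd}\rho$ sets of diameter at least $2^{-j}R$. So the family is $(s,O_{s,d}(\rho))$-thin for every $s>d$.

\begin{theorem}\label{thm:main}
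Let $G$ be a graph.
\begin{enumerate}[a)]
\item If $\beta_p(G)\le\sigma$ and $s>q$, then $G$ is the intersection graph of an $(s,\rho)$-thin family in $\R^{\lfloor q\rfloor+1}$, where $\rho$ depends only on $p,s,\sigma$.
\item If $G$ is a subgraph of the intersection graph of a $(q,\rho)$-thin family in $\R^d$, then $\beta_p(G)$ is bounded in terms of $p,d,\rho$.
\end{enumerate}
In particular, a class has a $p$-separator theorem for arbitrary costs for some $p>1$ if and only if its graphs are intersection graphs of families of bounded density in some fixed $\R^d$.
\end{theorem}

Part a) is the substance of the theorem, while b) follows by a standard argument. The two parts fit together tightly. Given a class, let $q^*$ be the infimum of $p/(p-1)$ over all $p$ for which it has a separator theorem for arbitrary costs. Then $q^*$ is also the infimum of all $s>1$ for which the class has $(s,\rho)$-thin representations with $\rho$ and the dimension bounded. The least dimension that admits representations of bounded density lies between $q^*$ and $\lfloor q^*\rfloor+1$. It is thus determined exactly unless $q^*$ is an integer.

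For bounded degree the sets can be replaced by disjoint balls.

\begin{definition}[Packings]
Let $\alpha\ge2$. An \emph{$\alpha$-packing} of $G$ in $\R^d$ consists of pairwise disjoint balls $B_v$, $v\in V$, with centers $x_v$ and radii $r_v>0$, such that
\[
|x_u-x_v|\le\alpha\min\{r_u,r_v\}\qquad\text{for all edges }uv .
\]
\end{definition}

A graph with an $\alpha$-packing is a subgraph of an $\alpha$-overlap graph in the sense of~\cite{mttv2}.

\begin{theorem}\label{thm:pack}
Let $G$ be a graph.
\begin{enumerate}[a)]
\item If $G$ has maximum degree at most $\Delta$ and $\beta_p(G)\le\sigma$, then $G$ has an $\alpha$-packing in $\R^{\lfloor q\rfloor+1}$, where $\alpha$ depends only on $p,\sigma,\Delta$.
\item If $G$ has an $\alpha$-packing in $\R^d$ with $d\ge2$, then its maximum degree and $\beta_{d/(d-1)}(G)$ are bounded in terms of $\alpha,d$.
\end{enumerate}
\end{theorem}

Part b) is in essence the geometric separator theorem, and we claim no novelty for it. Applied to subgraphs of $\Z^d$, it removes the logarithmic factor from the grid theorem of~\cite{steurer}, as conjectured there.

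We turn to consequences. Let $c\colon E\to\Rnn$ be edge costs. Following~\cite{steurer}, call a partition of $V$ into $k$ parts \emph{strictly balanced} if the weight of every part is within $(1-1/k)\norm w_\infty$ of $w(V)/k$. Let $\partial^k_\infty(G,c)$ be the least number such that, for all weights $w$, there is a strictly balanced partition in which the edges leaving any one part cost at most this number.

\begin{corollary}\label{cor:minmax}
For a class of graphs of bounded degree, the following are equivalent.
\begin{enumerate}[(i)]
\item For some $p>1$ we have $\partial^k_\infty(G,c)=O(\norm c_p/k^{1/p}+\norm c_\infty)$, uniformly in $G$, $c$ and $k$.
\item For some $p>1$ the class has a $p$-separator theorem for arbitrary costs.
\item For some $\alpha$ and $d$, all graphs in the class have $\alpha$-packings in $\R^d$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:minor}
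Every graph without a $K_h$ minor is the intersection graph of a family of density $O_h(1)$ in $\R^3$. If its maximum degree is $\Delta$, then it has an $O_{h,\Delta}(1)$-packing in $\R^3$.
\end{corollary}

A map from the vertices of a graph to hyperbolic space $\mathbb H^m$ is \emph{regular}~\cite{bst} if adjacent vertices have images at bounded distance and every unit ball contains the images of boundedly many vertices.

\begin{corollary}\label{cor:hyp}
A connected, possibly infinite, graph of bounded degree has a regular map to some $\mathbb H^m$ if and only if, for some $p>1$, its finite subgraphs have a $p$-separator theorem for arbitrary costs. In that case one can take $m=\lfloor q\rfloor+2$. In particular, $m=4$ suffices if the graph excludes a finite minor.
\end{corollary}

The costs are essential in all these statements.

\begin{proposition}\label{prop:example}
There is a class of graphs of maximum degree $6$ in which every $n$-vertex subgraph has balanced separators of size $O(\log n)$, but on which $\beta_p$ is unbounded for every $p>1$.
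\end{proposition}

Sections~\ref{sec:soft}--\ref{sec:assemble} prove part a) of both theorems. Section~\ref{sec:converse} proves part b) of both, and Corollary~\ref{cor:minor}. The remaining proofs are in the appendix.

\paragraph*{Further Notation.}
In Sections~\ref{sec:soft}--\ref{sec:assemble} we fix a graph $G=(V,E)$ with $n\ge1$ vertices and $\beta_p(G)\le\sigma$. We put $d=\lfloor q\rfloor+1$ and fix a real number $t$ with
\begin{equation}\label{eq:t}
d-1\le q<t<d .
\end{equation}
Let $\Omega$ be a set that contains one \emph{point} for every edge and two \emph{private points} for every vertex. Let $\Omega_v$ consist of the private points of $v$ and the points of the edges at $v$. Then $G$ is the intersection graph of the sets $\Omega_v$. Our task is to find a good injection $\vp\colon\Omega\to\R^d$, and we shall take $X_v=\vp(\Omega_v)$.

\section{Soft colorings}\label{sec:soft}

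Moving the two sides of a separator apart would stretch every vertex of the separator. This is not affordable, because only boundedly many large sets fit into one place. We need a partition whose parts fade into each other gradually.

A \emph{soft coloring} is a finite sequence of functions $\chi_i\colon\Omega\to[0,1]$ with pairwise disjoint supports. Its \emph{classes} and its \emph{variation} at a vertex $v$ are
\[
P_i=\{v:\chi_i\equiv1\text{ on }\Omega_v\},\qquad
\ell(v)=\max_{x,y\in\Omega_v}\sum_i|\chi_i(x)-\chi_i(y)| .
\]
The classes are disjoint, and $\ell$ vanishes on them. A vertex in no class is \emph{uncolored}. The main result of this section is the following.

\begin{proposition}[Soft Colorings]\label{prop:soft}
For every $\eta\in(0,1)$ there is $A=A(\eta,p,t,\sigma)$ such that for all weights $\mu\colon V\to[0,1]$ there is a soft coloring with these properties:
\begin{enumerate}[a)]
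\item every class has weight at most $\eta\mu(V)$;
\item the uncolored vertices have total weight at most $\eta\mu(V)+A$;
\item $\sum_v\ell(v)^t\le A$.
\end{enumerate}
\end{proposition}

We first turn separators into vertex lengths. The length $\omega(P)$ of a path $P$ is the sum of $\omega$ over all its vertices.

\begin{lemma}\label{lem:spread}
For every $\eta\in(0,1)$ there is $A_0=A_0(\eta,\sigma)$ such that for all weights $\mu$ there is $\omega\colon V\to[0,1]$ with $\norm\omega_q\le A_0$ and the following property. For every $u\in V$, the vertices that are joined to $u$ by a path $P$ with $\omega(P)\le\frac12$ have total weight at most $\eta\mu(V)$.
\end{lemma}

\begin{proof}
Call a set $S$ \emph{fine} if all components of $G-S$ have weight at most $\eta\mu(V)/2$. Given costs $\tau$, we construct a fine set in rounds. In each round, we take every remaining component that is too heavy and remove from it a balanced separator for the restriction of $\mu$ to that component. There are at most $\lceil\log_{3/2}(2/\eta)\rceil$ rounds, each with at most $2/\eta$ separators. So we obtain a fine set of cost at most $A_0\norm\tau_p$.

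By the minimax theorem, there is a random fine set $S$ with $\mathbb E\,\tau(S)\le A_0\norm\tau_p$ for all $\tau\ge0$ simultaneously. Hence $\omega(v)=\Pr[v\in S]$ satisfies $\norm\omega_q\le A_0$. A path with $\omega(P)\le\frac12$ avoids $S$ with probability at least $\frac12$. So each of the vertices in question lies in the component of $u$ in $G-S$ with probability at least $\frac12$. That component has weight at most $\eta\mu(V)/2$.
\end{proof}

Rounding lengths to a partition normally loses a factor $\log n$. Since $t>q$, we can afford to stretch the $k$-th longest vertex by a small power of $k$, and this stretching absorbs the loss.

\begin{proof}[Proof of Proposition~\ref{prop:soft}]
Take $\omega$ from Lemma~\ref{lem:spread}, and number the vertices $v_1,\dots,v_n$ by non-increasing $\omega$. Then $\omega(v_k)\le A_0k^{-1/q}$. Fix $\eps>0$ with $(1/q-\eps)t>1$, and put
\[
\theta=\eta/8,\qquad L=2A_0(2e^\eps/\eps+1),\qquad \bar\omega(v_k)=Lk^{\eps-1/q}.
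\]
Then $\sum_v\bar\omega(v)^t$ is bounded independently of $n$, and
\begin{equation}\label{eq:stretch}
\omega(v_k)\le (A_0/L)\,k^{-\eps}\,\bar\omega(v_k).
\end{equation}
Call $v$ \emph{short} if $\bar\omega(v)<\theta/4$. Only boundedly many vertices are not short.

A \emph{chain} is a sequence of points $x_0,\dots,x_m$ together with short vertices $u_1,\dots,u_m$ such that $x_{i-1},x_i\in\Omega_{u_i}$. Its length is $\sum_i\bar\omega(u_i)$. Let $D(x,y)\in[0,\infty]$ be the least length of a chain from $x$ to $y$. For every short $v_k$ take an independent exponential random variable $Y_k$ of mean $1$, and set
\[
f_k(x)=D(x,\Omega_{v_k})+2\ln k-Y_k,\qquad f(x)=\min_kf_k(x).
\]
Where $f_k$ is finite, define
\[
g_k(x)=\min_{j\ne k}f_j(x)-f_k(x),\qquad \chi_k(x)=\min\{1,\max\{0,g_k(x)\}/\theta\}.
\]
Elsewhere let $\chi_k=0$. At most one $g_k$ is positive at any point, so this is a soft coloring. Only short vertices can be colored, since all $\chi_k$ vanish on the private points of the others.

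The functions $f_k$ and $f$ are $1$-Lipschitz with respect to $D$, and $\chi_k$ is $(2/\theta)$-Lipschitz. Therefore $\ell(v)\le4\bar\omega(v)/\theta$ if $v$ is short, and $\ell(v)\le2$ always. This proves c).

\begin{claim}
With probability at least $\frac34$, the uncolored short vertices have weight at most $\eta\mu(V)$.
\end{claim}
\begin{pf}
Let $x$ be a private point of a short vertex $v$. Conditioning on all $Y_j$ with $j\ne k$ gives $\Pr[g_k(x)\ge2\theta]\ge e^{-2\theta}\Pr[g_k(x)>0]$. Summing over $k$, we find that with probability at least $e^{-2\theta}\ge1-2\theta$ some $g_k(x)$ is at least $2\theta$. In that case $g_k\ge2\theta-2\bar\omega(v)\ge\theta$ on $\Omega_v$, so $v\in P_k$. Now apply Markov's inequality.
\end{pf}

With probability at least $1-e^{-2}\pi^2/6>\frac34$, we also have $Y_k\le2\ln k+2$ for all $k$, and then $f\ge-2$. Fix an outcome in which both events occur. Then b) holds, because $\mu\le1$. Property a) follows from Lemma~\ref{lem:spread} and the next claim.

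\begin{claim}
Every $v\in P_k$ is joined to $v_k$ by a path $P$ with $\omega(P)\le\frac12$.
\end{claim}
\begin{pf}
Take a shortest chain from a private point $x_0$ of $v$ to $\Omega_{v_k}$. If $v=v_k$ it is empty, and otherwise $u_1=v$. So $u_1,\dots,u_m,v_k$ is a walk from $v$ to $v_k$, possibly with repetitions.

We have $f(x_0)=f_k(x_0)$, and $f_k$ drops by $\bar\omega(u_i)$ in the $i$-th step. As $f\le f_k$ and $f$ is $1$-Lipschitz, $f$ agrees with $f_k$ along the whole chain. If $u_i=v_j$, then $f(x_{i-1})\le f_j(x_{i-1})\le2\ln j$, that is, $j^{-\eps}\le e^{-\eps f(x_{i-1})/2}$. By~\eqref{eq:stretch},
\[
\sum_{i=1}^m\omega(u_i)\le\frac{A_0}L\sum_{i=1}^m\bigl(f(x_{i-1})-f(x_i)\bigr)e^{-\eps f(x_{i-1})/2}
\le\frac{A_0}L\int_{-2}^\infty e^{-\eps y/2}\,dy=\frac{A_0}L\cdot\frac{2e^\eps}\eps .
\]
Also $\omega(v_k)\le A_0/L$, because $v_k$ is short. The claim follows from the choice of $L$.
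\end{pf}
This completes the proof.
\end{proof}

\section{Refining a placement}\label{sec:refine}

The map $\vp$ is constructed from coarse scales to fine scales. In this section we describe a single step. The following notion records what is known at a given scale.

\begin{definition}[Placement, Load]
A \emph{placement at scale $\delta$} is a pair $(\vp,a)$ of maps $\vp\colon\Omega\to\R^d$ and $a\colon V\to(0,1]$ such that
\[
\diam\vp(\Omega_v)\le a(v)\,\delta\qquad\text{whenever }a(v)<1 .
\]
A vertex is \emph{large} if $a(v)=1$, and \emph{small} otherwise. It \emph{meets} a set $Y$ if $\vp(\Omega_v)$ does. The \emph{load} of $Y$ is
\[
\load(Y)=\sum_{v\text{ meets }Y}a(v)^t .
\]
For a cube $Q$ of the $\delta$-grid, $\load_r(Q)$ is the sum of the loads of all grid cubes whose centers are within distance $r\delta$ of the center of $Q$.
\end{definition}

When the scale shrinks by a factor $\lambda$, the contribution of a small vertex grows by a factor of about $\lambda^t$. But each cube splits into $\lambda^d$ subcubes, and $t<d$. So the loads stay bounded if they can be spread evenly over the subcubes, and soft colorings allow us to do so.

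We treat two cases together. In the \emph{bounded-degree case}, $G$ has maximum degree at most $\Delta$, and all constants may also depend on $\Delta$.

\begin{proposition}[Refinement]\label{prop:step}
There is $C_0=C_0(p,t)$ such that for every sufficiently large integer $\lambda$ there is $\Lambda=\Lambda(\lambda,p,t,\sigma)\ge1$ with the following property. Let $(\vp,a)$ be a placement at scale $\delta$ in which every cube of the $\delta$-grid has load at most $\Lambda$. Then there is a placement $(\vp',a')$ at scale $\delta/\lambda$, with loads denoted by $\load'$, such that
\begin{enumerate}[a)]
\item $\norm{\vp'(x)-\vp(x)}\le\frac98\delta$, and $\vp'(x)$ is within $\delta/8$ of the skeleton of the $\delta$-grid, for all $x\in\Omega$;
\item $a'\ge\min\{1,\lambda a\}$, and in the bounded-degree case $a'(v)=1$ whenever $v$ has a neighbor $u$ with $a(u)=1$;
\item $\load'(R)\le\Lambda$ for every cube $R$ of the $(\delta/\lambda)$-grid;
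\item $\sum_{R\subseteq Q}\load'(R)\le C_0\lambda^t\load_{12}(Q)$ for every cube $Q$ of the $\delta$-grid, where $R$ ranges over the $(\delta/\lambda)$-grid.
\end{enumerate}
The threshold for $\lambda$ depends only on $p$ and $t$.
\end{proposition}

We may assume $\delta=1$. In the rest of this section, $C$ denotes constants that depend only on $p$ and $t$ (and on $\Delta$ in the bounded-degree case). They do not depend on $\lambda$ or $\Lambda$.

A large vertex could meet every subcube of a cube, and then translating it would achieve nothing. We therefore begin by pushing all points into a set of dimension $d-1$.

\begin{lemma}\label{lem:collapse}
For every placement $(\vp,a)$ at scale $1$ there is a placement $(\psi,b)$ at scale $1$ such that $\psi(\Omega)$ lies in the skeleton, $\norm{\psi(x)-\vp(x)}\le1$ for all $x$, and $b\ge a$. The load of any grid cube $Q$ under $(\psi,b)$ is at most $C\load_8(Q)$, the latter taken under $(\vp,a)$. In the bounded-degree case, $b(v)=1$ for all neighbors $v$ of vertices with $a(u)=1$.
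\end{lemma}

\begin{proof}
In the bounded-degree case, we first raise $a(v)$ to $1$ for every neighbor $v$ of a large vertex. If such a $v$ was small and meets $Q$, then its large neighbor meets a cube that touches $Q$. So the new load of $Q$ is at most $(\Delta+1)\load_1(Q)$. From now on $a$ denotes the raised function.

In each grid cube $Q$ we choose a point $o_Q\notin\vp(\Omega)$ in the concentric cube of side $\frac12$. Let $\pi$ project $Q\setminus\{o_Q\}$ radially from $o_Q$ onto the boundary of $Q$. This map is the identity on the skeleton, so it is continuous away from the points $o_Q$. Its local Lipschitz constant at $x\in Q$ is at most $C_1/\norm{x-o_Q}$, for a constant $C_1\ge1$. Put $\psi=\pi\circ\vp$.

For a large vertex let $b(v)=1$. For a small vertex $v$, let $K_v$ be the convex hull of $\vp(\Omega_v)$. Its distance $y_v$ from the nearest point $o_Q$ is at most $\frac34$. Set $b(v)=\min\{1,C_1a(v)/y_v\}$, with $b(v)=1$ if $y_v=0$. Then $b\ge a$, and $(\psi,b)$ is a placement because $K_v$ is convex.

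It remains to choose the points $o_Q$. Let $I_Q$ be the set of small vertices with $\dist(K_v,Q)\le\frac34$. For $v\in I_Q$ put
\[
e_Q(v)=\min\{1,\,C_1a(v)/\dist(K_v,o_Q)\}^t .
\]
Then $b(v)^t\le\sum_{Q:v\in I_Q}e_Q(v)$. Fix $x\in K_v$. Distinguishing whether or not $\norm{x-o_Q}\ge2a(v)$, we see that
\[
e_Q(v)\le\bigl(2C_1a(v)/\norm{x-o_Q}\bigr)^t .
\]
Since $t<d$, the average of the right side over the possible positions of $o_Q$ is at most $Ca(v)^t$. So we can choose $o_Q$, separately for each $Q$, such that
\[
\sum_{v\in I_Q}e_Q(v)\le C\sum_{v\in I_Q}a(v)^t\le C\load_2(Q).
\]
A vertex that meets $Q$ under $\psi$ meets, under $\vp$, a cube that touches $Q$. If it is small, then every $Q'$ with $v\in I_{Q'}$ has its center within distance $3$ of the center of $Q$. The bound on the loads follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Take $(\psi,b)$ from Lemma~\ref{lem:collapse}. Let $\eta=\lambda^{-4d}$, let $A=A(\eta,p,t,\sigma)$ be as in Proposition~\ref{prop:soft}, and put
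\[
\Lambda=\max\{1,A/\eta^2\}.
\]

\emph{Local colorings.} For $z\in\Z^d$ let $V_z$ be the set of vertices $v$ for which $\psi(\Omega_v)$ meets $z+[-1,1]^d$. Let $\mu_z(v)=b(v)^t$ for $v\in V_z$, and $\mu_z(v)=0$ otherwise. The total $m_z=\mu_z(V)$ is at most $C\Lambda$.

If $m_z>\eta\Lambda$, we take the soft coloring that Proposition~\ref{prop:soft} gives for $\mu_z$. Note that then $A\le\eta m_z$. If $m_z\le\eta\Lambda$, we take the single function $\chi\equiv1$. Denote the functions, the classes, the variation and the set of uncolored vertices by $\chi_{z,i}$, $P_{z,i}$, $\ell_z$ and $U_z$. In both cases,
\begin{equation}\label{eq:local}
\mu_z(P_{z,i})\le C\eta\Lambda,\qquad \mu_z(U_z)+\sum_v\ell_z(v)^t\le3\eta\,m_z .
\end{equation}

\emph{The new placement.} The functions $\vartheta_z(y)=\prod_{k=1}^d\max\{0,1-|y_k-z_k|\}$ form a Lipschitz partition of unity on $\R^d$, and at every $y$ one of them is at least $2^{-d}$. Choose independent vectors $\xi_{z,i}$ uniformly from $[-\frac18,\frac18]^d$, and set
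\[
\vp'(x)=\psi(x)+\sum_z\vartheta_z(\psi(x))\sum_i\chi_{z,i}(x)\,\xi_{z,i}.
\]
Then a) holds. If $b(v)<1$, we compare two points of $\Omega_v$ by changing first the factors $\vartheta_z$ and then the factors $\chi_{z,i}$. This gives
\[
\diam\vp'(\Omega_v)\le C_2b(v)+\sum_{z:v\in V_z}\ell_z(v)
\]
for a constant $C_2\ge1$. So we obtain a placement at scale $1/\lambda$ by defining, for all $v$,
\[
a'(v)=\min\Bigl\{1,\ \lambda\Bigl(C_2b(v)+\sum_{z:v\in V_z}\ell_z(v)\Bigr)\Bigr\}.
\]
It satisfies b). Observe that $a'$ does not depend on the random vectors.

\emph{Loads.} Fix a unit grid cube $Q$. Let $Q^+$ be its $\frac18$-neighborhood, and let $W$ be the set of vertices $v$ for which $\psi(\Omega_v)$ meets $Q^+$. Only these vertices can meet $Q$ under $\vp'$. Let $N$ be the set of lattice points within distance $3$ of $Q$, and put $M=\sum_{z\in N}m_z$. By Lemma~\ref{lem:collapse},
\begin{equation}\label{eq:M}
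\sum_{v\in W}b(v)^t\le M\le C\load_{12}(Q)\le C\Lambda .
\end{equation}
If $v\in W$ and $b(v)<1$, then every $z$ with $v\in V_z$ lies in $N$. Call $v\in W$ \emph{irregular} if $v\in V_z\cap U_z$ for some $z\in N$, and \emph{regular} otherwise.

\begin{claim}\label{clm:irr}
The sum of $a'(v)^t$ over the irregular vertices is at most $C\lambda^t\eta M$.
\end{claim}
\begin{pf}
Every $v\in W$ satisfies $a'(v)^t\le C\lambda^t\bigl(b(v)^t+\sum_{z\in N}\ell_z(v)^t\bigr)$. This follows from the definition of $a'$ if $b(v)<1$, and it is trivial if $b(v)=1$. Sum over the irregular vertices and use~\eqref{eq:local}.
\end{pf}

\begin{claim}\label{clm:reg}
A regular vertex $v$ satisfies $a'(v)\le C_2\lambda b(v)$. Moreover, there is a number $n_v$ with $n_v\,a'(v)^t\le C\lambda^tb(v)^t$ such that $v$ always meets at most $Cn_v$ subcubes $R\subseteq Q$ under $\vp'$, and meets any given one with probability at most $Cn_v\lambda^{-d}$.
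\end{claim}
\begin{pf}
The first assertion is trivial if $b(v)=1$. Otherwise it holds because $\ell_z$ vanishes on colored vertices.

The set $\psi(\Omega_v)\cap Q^+$ has diameter at most $2b(v)$ and lies in the skeleton. So it can be divided into $n_v\le C(1+\lambda b(v))^{d-1}$ nonempty parts of diameter at most $1/\lambda$. If $\lambda b(v)\le1$, then $n_v\le C$. Otherwise $n_v\le C(\lambda b(v))^t$, since $d-1\le t$ by~\eqref{eq:t}. In both cases $n_va'(v)^t\le C\lambda^tb(v)^t$.

For $z\in N$ with $v\in V_z$, let $i(z)$ be the index of the class $P_{z,i}$ that contains $v$. If $x\in\Omega_v$ and $\psi(x)\in Q^+$, then $\vp'(x)=F(\psi(x))$, where
\[
F(y)=y+\sum_{z\in N:\,v\in V_z}\vartheta_z(y)\,\xi_{z,i(z)} .
\]
The map $F$ is $C$-Lipschitz. So the image of each part has diameter at most $C/\lambda$ and meets at most $C$ subcubes. For a fixed point $y$ in a part, one of the coefficients $\vartheta_z(y)$ in the sum is at least $2^{-d}$. Hence the random vector $F(y)$ has density at most $C$, and it falls within distance $C/\lambda$ of a given subcube with probability at most $C\lambda^{-d}$.
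\end{pf}

By the two claims, for every outcome,
\[
\sum_{R\subseteq Q}\load'(R)\le\lambda^d\cdot C\lambda^t\eta M+C\lambda^t\sum_{v\in W}b(v)^t\le C\lambda^tM .
\]
Together with~\eqref{eq:M}, this proves d).

For c), let $L_R$ be the part of $\load'(R)$ that is due to regular vertices. The remaining part is at most $C\lambda^t\eta\Lambda\le\Lambda/2$ for large $\lambda$, by Claim~\ref{clm:irr}.

\begin{claim}
For large $\lambda$ we have $\Pr[L_R>\Lambda/2]\le C\lambda^{-2d}$.
\end{claim}
\begin{pf}
By Claim~\ref{clm:reg} and~\eqref{eq:M}, we have $\mathbb E\,L_R\le C\lambda^{t-d}\Lambda$. This is at most $\Lambda/4$ for large $\lambda$, because $t<d$.

The variable $L_R$ depends only on the $\xi_{z,i}$ with $z\in N$. Changing $\xi_{z,i}$ affects only the regular vertices in $P_{z,i}\cap V_z$, so it changes $L_R$ by at most $C\lambda^t\mu_z(P_{z,i})$. The Efron--Stein inequality and~\eqref{eq:local} give
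\[
\operatorname{Var}L_R\le C\lambda^{2t}\sum_{z\in N}\sum_i\mu_z(P_{z,i})^2\le C\lambda^{2t}\eta\Lambda^2\le C\lambda^{-2d}\Lambda^2 .
\]
The claim follows from Chebyshev's inequality.
\end{pf}

Only finitely many of the events $\{L_R>\Lambda/2\}$ are possible, and each shares random vectors with at most $C\lambda^d$ others. For large $\lambda$, the Lov\'asz local lemma therefore gives an outcome in which none of them occurs. This proves c).
\end{proof}

\section{From placements to packings}\label{sec:assemble}

We now iterate Proposition~\ref{prop:step}. Given $s>q$, choose $t<s$ in~\eqref{eq:t}. For Theorem~\ref{thm:pack} we take $s=d$ and work in the bounded-degree case. Put $C_3=25^dC_0$, and fix an integer $\lambda\ge48$ that is large enough for Proposition~\ref{prop:step} and satisfies
\begin{equation}\label{eq:lambda}
C_3\lambda^{t-s}\le\tfrac12 .
\end{equation}
Let $\delta_j=\lambda^{-j}$. We start at scale $1$ with $\vp_0\equiv0$ and $a_0\equiv(2n)^{-1/t}$, so that all loads are at most $1\le\Lambda$. Proposition~\ref{prop:step} then yields placements $(\vp_j,a_j)$ at the scales $\delta_j$.

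By b), large vertices stay large and every vertex eventually becomes large. The \emph{level} $h(v)\ge1$ of $v$ is the first $j$ with $a_j(v)=1$. Let $J$ be greater than all levels. Let $\vp$ be an injection whose values are within $\delta_J/10$ of those of $\vp_J$, and put $X_v=\vp(\Omega_v)$. Then $G$ is the intersection graph of the sets $X_v$, and they have positive diameter. By a),
\begin{equation}\label{eq:drift}
\norm{\vp(x)-\vp_j(x)}\le2\delta_j\qquad(x\in\Omega,\ 0\le j\le J).
\end{equation}
Since $v$ is small at scale $\delta_{h(v)-1}$, it follows that
\begin{equation}\label{eq:diam}
\diam X_v\le5\lambda\,\delta_{h(v)} .
\end{equation}

\begin{lemma}\label{lem:count}
Let $0\le i\le j\le J$, and let $B$ be a cube of side at most $\delta_i$. The number of vertices $v$ with $h(v)\le j$ and $X_v\cap B\ne\emptyset$ is at most $30^d\Lambda(C_3\lambda^t)^{j-i}$.
\end{lemma}

\begin{proof}
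Let $T_j$ be the total load, under $(\vp_j,a_j)$, of the cubes of the $\delta_j$-grid that come within distance $13\delta_j$ of $B$. By~\eqref{eq:drift}, each vertex that we count contributes at least $1$ to $T_j$. By c), we have $T_i\le30^d\Lambda$.

A cube that occurs in $T_{j+1}$ lies in a cube $Q$ of the $\delta_j$-grid within distance $\delta_j$ of $B$. All cubes that occur in $\load_{12}(Q)$ then occur in $T_j$, and each of them arises from at most $25^d$ cubes $Q$. So d) gives $T_{j+1}\le C_3\lambda^tT_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}a)]
Let $B$ be a cube of side $R$. If $R\le\delta_J$, then $B$ meets at most $30^d\Lambda$ sets, by Lemma~\ref{lem:count} with $i=j=J$.

Suppose that $\delta_{i+1}<R\le\delta_i$ with $0\le i<J$. By~\eqref{eq:diam}, a vertex of level $j>i$ has $\diam X_v/R\le5\lambda^2\lambda^{-(j-i)}$. Lemma~\ref{lem:count} and~\eqref{eq:lambda} give
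\[
\sum_{v:\,X_v\cap B\ne\emptyset}\min\{1,\diam X_v/R\}^s
\le30^d\Lambda\Bigl(1+(5\lambda^2)^s\sum_{j>i}(C_3\lambda^{t-s})^{j-i}\Bigr)
\le30^d\Lambda\bigl(1+(5\lambda^2)^s\bigr).
\]
Finally, all sets lie in $[-2,2]^d$. So for $R>1$ the sum is at most the total of the corresponding sums for $4^d$ unit cubes.
\end{proof}

To obtain disjoint balls, we use the holes that Lemma~\ref{lem:collapse} has opened at every scale.

\begin{proof}[Proof of Theorem~\ref{thm:pack}a)]
By a) and~\eqref{eq:drift}, for every $j<J$ all points of $\vp(\Omega)$ lie within distance $\delta_j/8+2\delta_{j+1}\le\delta_j/6$ of the skeleton of the $\delta_j$-grid.

Assign to each vertex $v$ a cube $Q_v$ of the $\delta_{h(v)}$-grid that meets $X_v$. By Lemma~\ref{lem:count}, a cube is assigned to at most $30^d\Lambda$ vertices. So, for a constant $\gamma=\gamma(d,\Lambda)>0$, we can give these vertices disjoint balls of radius $\gamma\delta_{h(v)}$ inside the concentric cube of side $\delta_{h(v)}/2$.

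Balls of the same level are then disjoint. A ball of level $j$ has distance at least $\delta_j/4$ from the skeleton of the $\delta_j$-grid. A ball of a higher level lies within $\delta_j/6+\delta_{j+1}<\delta_j/4$ of this skeleton. Hence all balls are disjoint.

Let $uv$ be an edge. By b), the levels of $u$ and $v$ differ by at most one, so the radii differ by a factor of at most $\lambda$. The sets $X_u$ and $X_v$ intersect. By~\eqref{eq:diam}, the distance between the two centers is therefore at most $\sqrt d\,(1+5\lambda)(\delta_{h(u)}+\delta_{h(v)})$. This is at most a constant multiple of the smaller radius.
\end{proof}

\section{Separability of geometric and minor-free graphs}\label{sec:converse}

This section collects the known routes to separator theorems, in the form that we need. The first proof follows the method of Smith and Wormald~\cite{sw}.

\begin{proof}[Proof of Theorem~\ref{thm:main}b)]
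Let $\gamma=1/(3^d+1)$, and let costs $\tau$ and weights $w$ with $w(V)=1$ be given. It suffices to find a set $S$ of cost $O(\norm\tau_p)$ such that all components of $G-S$ have weight at most $1-\gamma$. Repeating this at most $\lceil1/\gamma\rceil$ times, with the weights restricted to the heaviest component, gives a balanced separator.

Put the weight of each vertex $v$ at a point of $X_v$. Let $B$ be a smallest cube that carries weight at least $\gamma$, and let $R$ be its side. If $R=0$, let $S$ consist of the vertices whose sets contain this point. There are at most $\rho$ of them, and we are done.

Otherwise let $B'$ be the concentric cube whose side is chosen uniformly from $[R,2R]$. Let $S$ consist of the vertices whose sets meet both $B'$ and its complement. Only sets that meet the concentric cube of side $2R$ can occur, and
\[
\Pr[v\in S]\le4\min\{1,\diam X_v/(2R)\}.
\]
By thinness and H\"older's inequality, $\mathbb E\,\tau(S)\le4\rho^{1/q}\norm\tau_p$.

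Each component of $G-S$ lies entirely inside or entirely outside $B'$. The weight outside is at most $1-\gamma$. The weight inside is at most $3^d\gamma=1-\gamma$, because $B'$ is covered by $3^d$ cubes of side less than $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pack}b)]
The radii of adjacent balls differ by a factor of at most $\alpha$. Comparing volumes, we see that the degrees are at most $(2\alpha^2)^d$. Let $X_v$ consist of $B_v$ and the centers of the neighbors of $v$. Then adjacent sets intersect, and $\diam X_v\le2\alpha r_v$.

Let $B$ be a cube of side $R$, and consider the sets $X_v$ that meet it. The balls $B_v$ with $r_v\le R$ are disjoint and lie within distance $2\alpha R$ of $B$. So the sum of their $r_v^d$ is $O_{\alpha,d}(R^d)$. If $r_v>R$, then the ball of $v$ or of one of its neighbors meets $B$ and has radius greater than $R/\alpha$. There are only $O_{\alpha,d}(1)$ such $v$. So the family is $(d,O_{\alpha,d}(1))$-thin, and Theorem~\ref{thm:main}b) applies.
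\end{proof}

Corollary~\ref{cor:minor} follows from Theorems~\ref{thm:main}a) and~\ref{thm:pack}a) with $p=q=2$, together with the next lemma. Its proof is that of Alon, Seymour and Thomas~\cite{ast}, with costs inserted. See~\cite{blr} for a closely related bound on flows.

\begin{lemma}\label{lem:ast}
If $G$ has no $K_h$ minor, then $\beta_2(G)\le h^{3/2}$.
\end{lemma}

\begin{proof}
Let $\tau\ne0$ and $w$ be given, and put $r=\sqrt h\,\norm\tau_2$.

\begin{claim}\label{clm:tree}
Let $A_1,\dots,A_k\subseteq H\subseteq V$ with $1\le k\le h$. Then either a connected set $T\subseteq H$ with $\tau(T)\le r$ meets all $A_i$, or there is $Z\subseteq H$ with $\tau(Z)\le r$ such that no component of $G[H]-Z$ meets all $A_i$.
\end{claim}
\begin{pf}
Take $k$ copies of $G[H]$. For $2\le i\le k$ and $v\in A_i$, join the copies of $v$ with numbers $i-1$ and $i$. Use $\tau$ as vertex lengths, and let $\kappa(u)$ be the least length of a path from the first copy of $A_1$ to $u$. If $\kappa(u)\le r$ for some $u$ in the last copy, then the projection of such a path serves as $T$.

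Otherwise choose $y$ uniformly from $(0,r)$. The vertices $u$ with $\kappa(u)-\tau(u)<y\le\kappa(u)$ meet every path from the first copy of $A_1$ to the last copy of $G[H]$. Their expected cost is at most $k\norm\tau_2^2/r\le r$. For a suitable $y$, their projection serves as $Z$.
\end{pf}

Suppose that no balanced separator has cost at most $hr$. Then for every $X$ with $\tau(X)\le hr$, the graph $G-X$ has a unique component $H(X)$ of weight greater than $\frac23w(V)$.

Consider disjoint, connected, pairwise adjacent sets $D_1,\dots,D_k$, with subsets $X_i\subseteq D_i$ of cost at most $r$, such that $H=H(X)$ avoids all $D_i$, where $X=\bigcup_iX_i$. Necessarily $k<h$, and $k=0$ is allowed. Choose such a system with $|H|$ minimum, and subject to this with $k$ minimum. The set $A_i$ of neighbors of $D_i$ in $H$ is nonempty, since otherwise $D_i$ could be dropped.

If a set $T$ as in Claim~\ref{clm:tree} exists, then adding $D_{k+1}=X_{k+1}=T$ makes $H$ smaller. For $k=0$, any vertex of $H$ serves as $T$. So we may assume that we have a set $Z$ as in the claim. Then $H'=H(X\cup Z)$ misses some $A_i$.

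Let $D_i'$ be the component of $G[D_i\cup(H\setminus H')]$ that contains $D_i$. It contains $A_i$. Put $X_i'=Z\cap D_i'$. The set $H\setminus D_i'$ contains $H'$, and all its outside neighbors lie in $(X\setminus X_i)\cup X_i'$. So replacing $D_i,X_i$ by $D_i',X_i'$ makes $H$ smaller, a contradiction.
\end{proof}

\section{Conclusion}

A class of graphs has a separator theorem for arbitrary costs exactly when it has a low-density representation in bounded dimension. For bounded degree, the min-max partitioning guarantees of~\cite{steurer} are therefore available for all costs precisely on the graphs that can be packed like meshes. The proof converts separators into soft colorings, and uses these to keep the load of every grid cube bounded through arbitrarily many scales.

Several questions remain. We do not know when the exponent $s=q$ can be attained in Theorem~\ref{thm:main}, or whether dimension two already suffices in Corollary~\ref{cor:minor}. For unbounded degree our sets are not balls, and it would be interesting to know whether the graph is always a subgraph of an intersection graph of balls of bounded ply. We have also made no attempt to obtain good constants or an efficient algorithm.

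\appendix

\section{Further proofs}

\subsection{Min-max decompositions and hyperbolic space}

The \emph{$p$-splittability} $\sigma_p(G,c)$ of~\cite{steurer} is the least number with the following property. For every $W\subseteq V$, all weights $w$ on $W$ and every $w^*\in[0,w(W)]$, there is $U\subseteq W$ with $|w(U)-w^*|\le\norm w_\infty/2$ whose boundary in $G[W]$ costs at most $\sigma_p(G,c)\norm{c_{|E(W)}}_p$. For maximum degree $\Delta$, the main theorem of~\cite{steurer} gives
\begin{equation}\label{eq:steurer}
\partial^k_\infty(G,c)=O_p\bigl(\sigma_p(G,c)\,(\norm c_p/k^{1/p}+\Delta\norm c_\infty)\bigr).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:minmax}]
Theorem~\ref{thm:pack} shows that (ii) and (iii) are equivalent.

Assume (ii). Given $c$ and $W$, let $\tau(v)$ be the total cost of the edges of $G[W]$ at $v$. Then $\norm\tau_p\le2\Delta\norm{c_{|E(W)}}_p$. We order $W$ recursively. If $\tau$ vanishes on the current set, any order will do. Otherwise we take a cheapest separator that is balanced for the weights $\tau^p$. We list the components one after another, each ordered recursively, and then the separator.

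A prefix of this order splits at most one component at each depth. So its boundary costs at most $\beta_p(G)\norm\tau_p\sum_{j\ge0}(2/3)^{j/p}$. Some prefix has weight within $\norm w_\infty/2$ of $w^*$. Hence $\sigma_p(G,c)=O_p(\Delta\beta_p(G))$, and~\eqref{eq:steurer} gives (i).

Assume (i), and let $\tau$ and $w$ be given. A vertex of weight at least $w(V)/3$ is a balanced separator by itself. If there is none, put $c(uv)=\tau(u)+\tau(v)$, so that $\norm c_p\le2\Delta\norm\tau_p$. Take a strictly balanced partition into two parts whose cut costs $O(\norm c_p)$. Both parts have weight at most $\frac23w(V)$. So the endpoints of the cut edges form a balanced separator of cost $O(\norm\tau_p)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
We use the upper half-space model. Given an $\alpha$-packing in $\R^d$, map $v$ to $(x_v,r_v)\in\mathbb H^{d+1}$. The hyperbolic cosine of the distance between the images of $u$ and $v$ is
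\[
1+\frac{|x_u-x_v|^2+(r_u-r_v)^2}{2r_ur_v}.
\]
This is at least $3$ for $u\ne v$, and it is bounded in terms of $\alpha$ for adjacent vertices.

For an infinite graph, apply Theorem~\ref{thm:pack}a) to larger and larger balls around a fixed vertex. Normalize the image of this vertex by an isometry, and pass to a pointwise convergent subsequence. The limit satisfies the same two bounds, so it is regular. The statement on minors follows from Lemma~\ref{lem:ast}.

Conversely, consider a regular map to $\mathbb H^m$, where we may assume $m\ge2$. Move the images one at a time, each by a distance of at most $1$. Since only boundedly many images are near any given one, we can make them pairwise $\gamma$-separated for a constant $\gamma>0$. The hyperbolic balls of radius $\gamma/3$ around them are disjoint Euclidean balls in $\R^m$, with radii proportional to their heights. They form an $\alpha$-packing for a constant $\alpha$, and Theorem~\ref{thm:pack}b) applies.
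\end{proof}

\subsection{Unit costs do not suffice}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
Let $F$ be a $3$-regular expander on $m$ vertices, and let $L=2^m$. We replace each edge $uv$ of $F$ by a gadget. It consists of two complete binary trees of depth $L$, rooted at $u$ and at $v$, whose corresponding leaves are joined by paths of length $L$. The resulting graph $G$ has maximum degree $6$.

Every cycle of $G$ contains one of the joining paths. So a subgraph on $n<L$ vertices is a forest. Each gadget is series-parallel, so $G$ has treewidth at most $m+2$, which is at most $\log_2n+2$ for $n\ge L$. Hence every $n$-vertex subgraph has balanced separators of size $O(\log n)$.

Give cost $2^{-i}$ to the tree vertices of depth $i$, and cost $2^{-L}$ to the inner vertices of the joining paths. Each gadget contributes at most
\[
2\sum_{i\ge0}2^{i(1-p)}+L\,2^{L(1-p)}=O_p(1)
\]
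to $\norm\tau_p^p$. Therefore $\norm\tau_p=O_p(m^{1/p})$.

In a gadget, consider the path from $u$ to $v$ through a uniformly random pair of corresponding leaves. It contains a vertex $x$ of the gadget with probability $\tau(x)$. So a set that meets all these paths has cost at least $1$ within the gadget.

Now put weight $1$ on the vertices of $F$ and weight $0$ elsewhere. Since $F$ is an expander, a balanced separator must meet all these paths in $\Omega(m)$ gadgets. Every vertex lies in at most three gadgets, so the separator costs $\Omega(m)$. Thus $\beta_p(G)=\Omega_p(m^{1-1/p})$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ast} N.~Alon, P.~Seymour, and R.~Thomas. A separator theorem for nonplanar graphs. \emph{J. Amer. Math. Soc.} 3, 1990.

\bibitem{bs} I.~Benjamini and O.~Schramm. Lack of sphere packing of graphs via nonlinear potential theory. \emph{J. Topol. Anal.} 5, 2013.

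\bibitem{bst} I.~Benjamini, O.~Schramm, and \'A.~Tim\'ar. On the separation profile of infinite graphs. \emph{Groups Geom. Dyn.} 6, 2012.

\bibitem{blr} P.~Biswal, J.~R. Lee, and S.~Rao. Eigenvalue bounds, spectral partitioning, and metrical deformations via flows. \emph{J. ACM} 57, 2010.

\bibitem{carrasco} M.~Carrasco Piaggio. On the conformal gauge of a compact metric space. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46, 2013.

\bibitem{cls} J.~Conroy, H.~Le, and J.~Spalding-Jamieson. $K_h$-minor-free graphs have balanced separators of size $O(h\sqrt n)$. arXiv:2611.00663, 2026.

\bibitem{djidjev} H.~N. Djidjev. Partitioning planar graphs with vertex costs: algorithms and applications. \emph{Algorithmica} 28, 2000.

\bibitem{dvorak} Z.~Dvo\v r\'ak. On weighted sublinear separators. arXiv:2007.11853, 2020.

\bibitem{boxes} Z.~Dvo\v r\'ak,~D. Gon\c calves, A.~Lahiri, J.~Tan, and T.~Ueckerdt. On comparable box dimension. arXiv:2203.07686, 2022.

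\bibitem{efn} M.~Elkin, A.~Filtser, and O.~Neiman. Prioritized metric structures and embedding. \emph{SIAM J. Comput.} 47, 2018.

\bibitem{ff} H.~Federer and W.~H. Fleming. Normal and integral currents. \emph{Ann. of Math.} 72, 1960.

\bibitem{gm} H.~Gazit and G.~L. Miller. Planar separators and the Euclidean norm. In \emph{SIGAL International Symposium on Algorithms}, 1990.

\bibitem{gg} M.~Gromov and L.~Guth. Generalizations of the Kolmogorov--Barzdin embedding estimates. \emph{Duke Math. J.} 161, 2012.

\bibitem{hq} S.~Har-Peled and K.~Quanrud. Approximation algorithms for polynomial-expansion and low-density graphs. \emph{SIAM J. Comput.} 46, 2017.

\bibitem{hmt} D.~Hume, J.~M. Mackay, and R.~Tessera. Poincar\'e profiles of groups. \emph{Rev. Mat. Iberoam.} 36, 2020.

\bibitem{keith} S.~Keith and T.~Laakso. Conformal Assouad dimension and modulus. \emph{Geom. Funct. Anal.} 14, 2004.

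\bibitem{kl} R.~Krauthgamer and J.~R. Lee. The intrinsic dimensionality of graphs. \emph{Combinatorica} 27, 2007.

\bibitem{lin} X.~Lin. On separators in $K_h$-minor-free graphs. arXiv:2610.40270, 2026.

\bibitem{lt} R.~J. Lipton and R.~E. Tarjan. A separator theorem for planar graphs. \emph{SIAM J. Appl. Math.} 36, 1979.

\bibitem{mpx} G.~L. Miller, R.~Peng, and S.~C. Xu. Parallel graph decompositions using random shifts. In \emph{SPAA}, 2013.

\bibitem{mttv1} G.~L. Miller, S.-H. Teng, W.~Thurston, and S.~A. Vavasis. Separators for sphere-packings and nearest neighbor graphs. \emph{J. ACM} 44, 1997.

\bibitem{mttv2} G.~L. Miller, S.-H. Teng, W.~Thurston, and S.~A. Vavasis. Geometric separators for finite-element meshes. \emph{SIAM J. Sci. Comput.} 19, 1998.

\bibitem{nn} A.~Naor and O.~Neiman. Assouad's theorem with dimension independent of the snowflaking. \emph{Rev. Mat. Iberoam.} 28, 2012.

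\bibitem{sw} W.~D. Smith and N.~C. Wormald. Geometric separator theorems and applications. In \emph{FOCS}, 1998.

\bibitem{steurer} D.~Steurer. Tight bounds on the min-max boundary decomposition cost of weighted graphs. arXiv preprint, June 2006.

\end{thebibliography}

\end{document}
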